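\documentclass[11pt]{amsart}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BG}{\mathbb{G}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Aut}{\mathrm{Aut}^{\mathrm{gr}}}

\begin{document}
\title{Rigidity of the cohomology of character varieties}
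\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all graded automorphisms of the rational cohomology ring of the twisted $\GL_n$-character variety, in every genus $g\geq 2$ and rank $n\geq 3$. They form the group $\GL_{2g}\times\GSp_{2g}\times\BG_m$. Consequently the cup product alone determines the mixed Hodge structure of the character variety and the perverse filtration of the Hitchin system. We also classify integral forms. Modulo the classes of degree one, the rings that agree with the integral cohomology at every prime are exactly those of the Galois conjugates, and the Galois group of the real cyclotomic field permutes them simply transitively. This implies a conjecture of Shen and Zhang.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

Varieties are complex and cohomology has rational coefficients, unless we say otherwise.

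\subsection{Character varieties and their cohomology}\label{sec0.1}

Fix a smooth connected projective curve $C$ of genus $g\geq 2$, a rank $n\geq 3$, and an integer $d$ prime to $n$. Put $\xi_n=e^{2\pi\sqrt{-1}/n}$. The character variety
\[
M=M_{n,d}=\Big\{(a_j,b_j)\in\GL_n^{2g}:\ \prod_{j=1}^g[a_j,b_j]=\xi_n^d\Big\}\big/\mathrm{PGL}_n
\]
is smooth and affine. Non-abelian Hodge theory identifies the underlying manifold with the moduli space of stable Higgs bundles of rank $n$ and degree $d$ on $C$.

Let $\CU$ be a universal bundle on $C\times M$. We define $P_k\in H^{2k}(C\times M)$ and the \emph{tautological classes} $p_k(\gamma)\in H^*(M)$ by
\begin{equation}\label{taut}
\mathrm{ch}(\CU)\,e^{-c_1(\CU)/n}=\sum_{k\geq0}\frac{P_k}{k!},\qquad
p_k(\gamma)=\int_C\gamma\,P_k\quad (k\geq 2,\ \gamma\in H^*(C)).
\end{equation}
Let $R$ be the subring that they generate. It is the cohomology of the $\mathrm{PGL}_n$-character variety, it does not depend on $d$, and
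\begin{equation}\label{product}
H^*(M)=\textstyle\bigwedge^\bullet H^1(M)\otimes R .
\end{equation}
Besides the degree, this ring has a second grading, the \emph{Chern grading}. In it $H^1(M)$ has weight $1$ and $p_k(\gamma)$ has weight $k$. By Shende \cite{Sh}, it splits both the weight and the Hodge filtration of the affine variety $M$. By the $P=W$ theorem \cite{dCHM,MS,HMMS}, it also splits the perverse filtration of the Hitchin system.

Each of these filtrations is defined through an algebraic structure on $M$. There is no general reason for topology to remember them: for instance, the Higgs moduli space is the same manifold and has pure cohomology.

\begin{question}\label{q}
Does the graded ring $H^*(M)$ determine the filtration $P=W$ and the tautological classes?
\end{question}

\subsection{Cohomological automorphisms}

Let
\[
G=\GSp(H^1(C))\times\BG_m,
\]
and let $\chi$ be the similitude character. Monodromy and the two gradings give an action of $G$ on $R$ \cite{dCMSZ}. An element $(\varrho,t)$ acts by
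\begin{equation}\label{action}
p_k(1)\mapsto\chi(\varrho)t^kp_k(1),\qquad p_k(\delta)\mapsto t^kp_k(\varrho\delta),\qquad p_k(\pt)\mapsto t^kp_k(\pt),
\end{equation}
where $\delta\in H^1(C)$. Our main theorem says that there are no further symmetries.

\begin{thm}\label{thmA}
Let $g\geq2$, $n\geq3$, and let $K$ be a field of characteristic zero. The groups of $K$-algebra automorphisms preserving the cohomological degree are
\[
\Aut(R\otimes K)=G(K),\qquad \Aut\big(H^*(M,K)\big)=\GL\big(H^1(M,K)\big)\times G(K).
\]
\end{thm}

This answers Question \ref{q} affirmatively.

\begin{cor}\label{corA}
Every isomorphism of graded rings $H^*(M_{n,d})\to H^*(M_{n,d'})$ preserves the Chern grading. It is therefore an isomorphism of the mixed Hodge structures of the character varieties, and it matches the perverse filtrations of the Hitchin systems. It acts on tautological classes by \eqref{action}.
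\end{cor}

In particular, these structures are preserved by every homotopy equivalence.

\subsection{Integral forms and Galois conjugation}

For fixed $n$, the varieties $M_{n,d}$ are Galois conjugate. Following Shen and Zhang \cite{SZ}, let $L_d\subset R$ be the image of $H^*(M_{n,d},\BZ)$ in the quotient $R=H^*(M)/(H^1(M))$. Comparison with \'etale cohomology shows that the rings $L_d\otimes\BZ_p$ do not depend on $d$.

The \emph{genus} of $L_d$ is the set of isomorphism classes of graded rings $L$, free of finite rank over $\BZ$, such that $L\otimes\BZ_p\simeq L_d\otimes\BZ_p$ for every prime $p$. Galois conjugation produces members of the genus. The next theorem says that it produces all of them, and determines the repetitions.

\begin{thm}\label{thmB}
Let $g\geq2$ and $n\geq3$.
\begin{enumerate}
\item[(a)] The assignment $d'\mapsto L_{d'}$ is a bijection from $(\BZ/n\BZ)^\times/\{\pm1\}$ onto the genus of $L_d$. Thus $\mathrm{Gal}\big(\BQ(\xi_n+\xi_n^{-1})/\BQ\big)$ acts simply transitively on the genus.
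\item[(b)] We have $\Aut(L_d)\simeq\GSp_{2g}(\BZ)$, and each element of this group is induced by an algebraic automorphism of the character variety.
\end{enumerate}
\end{thm}

The injectivity in (a) gives \cite[Conjecture 0.4]{SZ}.

\begin{cor}\label{corB}
The graded rings $H^*(M_{n,d},\BZ)$ and $H^*(M_{n,d'},\BZ)$ are isomorphic exactly when $d'\equiv\pm d\pmod n$.
\end{cor}

\subsection{A second-order operator}

The proof does not use a presentation of $R$. It rests on the fact that the Lefschetz operator dual to the class spanning $R^2$ is a differential operator of order two. Put $N=(n^2-1)(g-1)$. Derivations are understood in the graded sense.

\begin{thm}\label{thmC}
There is a linear operator $\Box$ on $R$, lowering both degree and weight by $2$, with the following properties.
\begin{enumerate}
\item[(a)] The bracket $\{u,v\}=\Box(uv)-\Box(u)v-u\Box(v)$ is a derivation in each argument, and
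\begin{equation}\label{bracket}
\{p_k(\gamma),p_l(\gamma')\}=kl\int_C\gamma\gamma'\Big(P_{k+l-2}-\frac1nP_{k-1}P_{l-1}\Big).
\end{equation}
\item[(b)] Let $e$ be multiplication by $p_2(1)/2$, and let $h$ act on classes of weight $w$ by $w-N$. Then $(e,h,-\Box)$ is an $\mathfrak{sl}_2$-triple.
\item[(c)] We have $\Box^2\big(p_3(1)^2\big)=-\frac{36}{n}(g-1)(n^2-4)\,p_2(\pt)$.
\end{enumerate}
\end{thm}

The central step is to deduce the following statement.

\begin{thm}\label{thmD}
Let $K$ be a field of characteristic zero. Every $K$-derivation of $R\otimes K$ of negative degree vanishes, and every $K$-derivation of degree zero preserves the weight.
\end{thm}

Here is the idea. A derivation $D$ which raises the weight by $m$ and commutes with $e$ satisfies $\mathrm{ad}(\Box)^{m+1}D=0$. On the other hand, powers of $\Box$ contract products of classes of degrees $3$ and $4$ to single tautological classes. Together, these two facts propagate the vanishing of $D$ from the lowest generators to all the others. Once automorphisms are known to preserve the weight, they preserve the bracket up to a scalar, and so they are determined in degrees at most $4$.

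\subsection{Relations to other work}

Shen and Zhang \cite{SZ} introduced the problem of computing $\Aut(R)$, in connection with a question of Hausel \cite{Ha} on Galois conjugate character varieties. They computed $L_d$ in degree $4$, and reduced their conjecture to a property of the action of $\Aut(R)$ on $R^4$. For $(g,n)=(2,5)$ they found the first relation of $R$ by computer, and used it to identify the identity component of $\Aut(R)$. We use their computation of $L^4_d$ in Section \ref{sec5}. For one-dimensional sheaves on $\mathbb P^2$, Lim, Moreira and Pi \cite{LMP} used explicit relations to constrain isomorphisms of cohomology rings.

The existence of an operator as in Theorem \ref{thmC} should be credited to Hausel, Mellit, Minets and Schiffmann \cite{HMMS}, who obtain it from Hecke modifications as part of an action of Hamiltonian vector fields; see also \cite{DHKSV}. We need exact formulas on $R$, homogeneous for the Chern grading, and so we give a direct construction. It uses the lattice action on parabolic Higgs bundles familiar from Yun's work \cite{Yun}, and the passage between parabolic and ordinary moduli spaces used in \cite{Me,HMMS}. Part (b) recovers Mellit's curious hard Lefschetz theorem \cite{Me}. An analogous operator for Jacobians is due to Polishchuk \cite{Po}. The use of hard Lefschetz to exclude derivations of negative degree goes back to Blanchard \cite{Bl}.

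Our results are limited to closed curves and coprime degree. Theorem \ref{thmB} classifies rings; we do not classify the spaces with the same profinite homotopy type as $M$.

\section{Tautological classes and gradings}\label{sec1}

Choose a symplectic basis $\delta_1,\dots,\delta_{2g}$ of $H^1(C,\BZ)$, with $\delta_i\delta_{g+i}=\pt$. The generators used in \cite{SZ} are
\[
\alpha_k=\frac{p_k(1)}{k!},\qquad\psi_{k,j}=\frac{p_k(\delta_j)}{k!},\qquad\beta_k=\frac{p_k(\pt)}{k!},\qquad 2\leq k\leq n.
\]
Note that $P_1=0$. For $k>n$ the class $P_k$ is a weighted homogeneous polynomial in $P_2,\dots,P_n$, so $p_k(\gamma)$ has weight $k$ for all $k\geq 2$.

\subsection{Known facts}\label{sec1.1}

The decomposition \eqref{product}, the Chern grading, and the independence of $d$ of the ring $R$ with its tautological classes are stated in \cite[Theorem 0.3]{SZ}; they rest on \cite{Ma,Sh,dCMSZ}. The action \eqref{action} of $G(\BQ)$ is recalled in \cite[\S4.1]{SZ}. Since $G(\BQ)$ is Zariski dense, it extends to an action of the algebraic group $G$.

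The generators satisfy no relation in degrees less than $4g(n-1)-2n$ \cite[\S0.4]{SZ}. This bound is at least $10$. We only need the following consequences:
\begin{equation}\label{low}
\begin{gathered}
R^2=\BQ\alpha_2\neq0,\qquad p_2:H^1(C)\xrightarrow{\ \simeq\ }R^3,\qquad p_3(\delta_j)\neq0,\\
\alpha_2^2,\ \alpha_3,\ \beta_2\ \text{ form a basis of }R^4 .
\end{gathered}
\end{equation}
These three basis vectors have weights $4,3,2$. An element $(\varrho,t)\in G$ can be read off from its action on $\alpha_2$, $\alpha_3$ and $R^3$. In particular $G$ acts faithfully.

\subsection{The defect}\label{sec1.2}

The \emph{defect} of a bihomogeneous class is its degree minus its weight. The class $p_k(\gamma)$ has degree $2k-2+\deg\gamma$ and defect $k-2+\deg\gamma$. Let $\fm\subset R$ be the ideal spanned by the classes of positive defect, and let $\fn=(\alpha_2)+\fm$ be the ideal of classes of positive degree. Inspection of the generators gives the following.

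\begin{lem}\label{lem:defect}
\begin{enumerate}
\item[(a)] The classes of defect $0$ form the subring $\BQ[\alpha_2]$. Those of defect $1$ are spanned over $\BQ[\alpha_2]$ by $R^3$ and $\alpha_3$.
\item[(b)] For $k\geq1$, the classes of defect $k$ are spanned over $\BQ[\alpha_2]$, modulo $\fm^2$, by
\[
p_k(\pt),\qquad p_{k+1}(\delta_j),\qquad p_{k+2}(1).
\]
These have degrees $2k$, $2k+1$, $2k+2$, and the first is absent when $k=1$.
\item[(c)] A nonzero class of defect $k$ has degree at least $2k$.
\end{enumerate}
\end{lem}

\section{Hecke modifications and proof of Theorem \ref{thmC}}\label{sec2}

\subsection{A moving puncture}

Choose distinct complex numbers $r_1,\dots,r_n$ with sum zero, such that no nonempty proper subsum vanishes. Let $\CN$ be the moduli space of tuples $(x,s,E,\theta,F_\bullet)$ as follows:
\begin{itemize}
\item $x\in C$ and $s\in\BC$;
\item $(E,\theta:E\to E\otimes\omega_C(x))$ is a stable Higgs bundle of rank $n$ and degree $d$;
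\item $F_\bullet$ is a complete flag in $E_x$ preserved by $\mathrm{res}_x\theta$, and $\mathrm{res}_x\theta$ acts on $\ell_i=F_i/F_{i-1}$ by $sr_i$.
\end{itemize}
This is a quasi-projective moduli space with a proper Hitchin map \cite{Ni,Yo1}. It carries a universal bundle $\CE$ because $(n,d)=1$. We write $\CN_s$ for the fibre over $s$.

\begin{lem}\label{lem:family}
The map $(x,s):\CN\to C\times\BC$ is smooth of relative dimension $\dim M+n(n-1)$. For every $s$, the restriction $H^*(\CN)\to H^*(\CN_s)$ is an isomorphism.
\end{lem}

\begin{proof}
Relative deformations are governed by the complex
\[
[\,\cdot\,,\theta]:\ \mathcal{E}nd^{\mathrm{par}}(E)\longrightarrow\mathcal{E}nd^{\mathrm{spar}}(E)\otimes\omega_C(x)
\]
of parabolic and strongly parabolic endomorphisms \cite{Yo2}. It is Serre self-dual, and stability gives $\mathbb H^0=\BC$. Hence the trace identifies $\mathbb H^2$ with $H^1(C,\omega_C)$. The trace of an obstruction is the obstruction to deforming $(\det E,\mathrm{tr}\,\theta)$. It vanishes, because $\sum r_i=0$ makes this an ordinary rank one Higgs bundle. This proves smoothness, and Riemann--Roch gives the dimension.

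Let $\BG_m$ scale $\theta$ and $s$. The Hitchin base is a vector bundle over $C$ on which $\BG_m$ has positive weights. So the fixed locus in $\CN$ is proper, and every orbit has a limit at $0$; that is, $\CN$ is semiprojective. For a smooth equivariant map from a smooth semiprojective variety onto a line of positive weight, restriction to any fibre is an isomorphism on cohomology; see \cite[Corollary 1.3.3]{HRV} and its proof.
\end{proof}

We use the lemma to identify the rings $H^*(\CN)$, $H^*(\CN_0)$ and $H^*(\CN_1)$. Define $P_k$ and $p_k(\gamma)$ on $\CN$ by \eqref{taut}, with $\CE$ in place of $\CU$, and put
\[
X_i=c_1(\ell_i)-\frac1n\sum_jc_1(\ell_j),\qquad \kappa=x^*c_1(\omega_C),\qquad\Delta=\prod_{i<j}(X_i-X_j).
\]
Let $B\subset H^*(\CN)$ be the subring generated by $x^*H^*(C)$, the $X_i$, and the $p_k(\gamma)$. Let $\Gamma\subset C\times\CN$ be the graph of $x$. Its class satisfies
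\begin{equation}\label{graph}
\Gamma\cdot P_k=\Gamma\cdot\sum_iX_i^k,\qquad\int_C\gamma\,\Gamma=x^*\gamma .
\end{equation}

\subsection{Derivations from Hecke modifications}

Let $\ft\subset\BQ^n$ be the hyperplane of vectors with sum zero, and let $\epsilon_i\in\ft$ be the orthogonal projection of the $i$-th coordinate vector. For a polynomial $Q$ on $\ft$, write $Q_i$ for its derivative along $\epsilon_i$. If $Q$ is symmetric, we express it in power sums and substitute the classes $P_k$; the result is denoted by $Q[P]$.

\begin{lem}\label{lem:hecke}
There are derivations $\partial_1,\dots,\partial_n$ of $B$ of degree zero, vanishing on $x^*H^*(C)$, such that
\[
\partial_i\,Q(X)=-\kappa\,Q_i(X),\qquad \partial_i\int_C\gamma\,Q[P]=x^*\gamma\cdot Q_i(X).
\]
Here $Q$ is arbitrary in the first formula and symmetric in the second.
\end{lem}

\begin{proof}
We work on $\CN_1$. The residue has distinct eigenvalues, so on the formal neighbourhood of $x$ the Higgs bundle splits canonically into rank one summands. For $m\in\BZ^n\cap\ft$, twist the $i$-th summand by $\CO(m_ix)$. The new Higgs bundle has the same degree and the same residue eigenvalues. It is stable: on a nonzero proper invariant subbundle, the trace of $\theta$ would be a form with a single pole and nonzero residue.

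This construction works in families and defines a morphism $\tau_m:\CN_1\to\CN_1$ over $C$. Up to a line bundle from $\CN_1$, the pullback of $\CE$ has $K$-theory class
\[
[\CE]+\sum_i[\ell_i]\big([\CO(m_i\Gamma)]-1\big),
\]
and its eigenlines at $x$ are $\ell_i\otimes x^*\omega_C^{-m_i}$. The first Chern class of the displayed element is $c_1(\CE)$, since $\sum m_i=0$. Therefore
\[
\tau_m^*X_i=X_i-m_i\kappa,\qquad\tau_m^*P_k=P_k+\sum_i\big((X_i+m_i\Gamma)^k-X_i^k\big).
\]
For each $b\in B$, the class $\tau_m^*b$ is thus a polynomial in $m$ with coefficients in $B$ and constant term $b$. Let $\partial_mb$ be its linear term, which makes sense for all $m\in\ft$. As $\tau_m^*$ is a ring homomorphism, $\partial_m$ is a derivation. Put $\partial_i=\partial_{\epsilon_i}$. The two formulas follow from the chain rule and \eqref{graph}.
\end{proof}

\subsection{Proof of Theorem \ref{thmC}}

On $\CN_0$ the residue is a section of the bundle of endomorphisms of $E_x$ which strictly lower the flag. This bundle has rank $\binom n2$ and Euler class $\Delta$. The zero scheme of the section is the flag bundle of $\CU$, so we have maps
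\[
\CN_0\xleftarrow{\ \iota\ }\mathrm{Fl}\xrightarrow{\ \pi\ }C\times M .
\]
By Lemma \ref{lem:family}, $\mathrm{Fl}$ has the expected codimension. Hence $\iota_*1=\Delta$.

Put $\varpi=\frac{(-1)^{n(n-1)/2}}{n!}\,\pi_*\iota^*$. The usual formula for integration along a flag bundle reads
\begin{equation}\label{push}
\varpi\big(Q(X)\big)=\Big(\frac1{n!}\sum_{\sigma\in\mathfrak S_n}\sigma(Q/\Delta)\Big)[P].
\end{equation}

Write $u\in R$ as a polynomial in tautological classes, and let $\tilde u\in B$ be the same polynomial on $\CN$. The class $\Delta\tilde u=\iota_*\iota^*\tilde u=\iota_*\pi^*u$ depends only on $u$. So we may define
\[
\Box u=\frac12\int_C\varpi\Big(\sum_i\partial_i^2(\Delta\tilde u)\Big).
\]
Give $X_i$ weight $1$ and $x^*\gamma$ weight $0$. Each $\partial_i$ takes a monomial in the generators of $B$ to a polynomial whose weight is one less. By \eqref{push}, it follows that $\Box u\in R$, and that $\Box$ lowers degree and weight by $2$.

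\medskip
\noindent(a) We have $\partial_i^2\Delta=0$ because $\kappa^2=0$. The Leibniz rule and the projection formula give
\[
\{u,v\}=\int_C\varpi\Big(\Delta\sum_i\partial_i\tilde u\,\partial_i\tilde v\Big),
\]
which is a derivation in each argument. By Lemma \ref{lem:hecke},
\[
\partial_ip_k(\gamma)=k\,x^*\gamma\cdot\Big(X_i^{k-1}-\frac1n\sum_jX_j^{k-1}\Big).
\]
Substituting this and using \eqref{push}, we obtain \eqref{bracket}.

\medskip
\noindent(b) For symmetric $Q$, Lemma \ref{lem:hecke} and $c_1(\omega_C)=(2g-2)\pt$ give
\begin{equation}\label{radial}
\Box\int_CQ[P]=-(g-1)\int_C\pt\cdot(\mathcal LQ)[P],
\end{equation}
where
\[
\mathcal LQ=\sum_iQ_{ii}+2\sum_{i<j}\frac{Q_i-Q_j}{X_i-X_j}.
\]
On the power sums $s_k=\sum_iX_i^k$ one finds
\begin{equation}\label{values}
\mathcal Ls_2=2(n^2-1),\qquad\mathcal Ls_4=\Big(8n-\frac{12}n\Big)s_2,\qquad\mathcal L(s_2^2)=4(n^2+1)s_2 .
\end{equation}
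The first value gives $\Box\alpha_2=-N$. By \eqref{bracket}, the derivation $\{\alpha_2,\cdot\}$ multiplies each class by its weight. Hence $[\Box,e]=h$. The other two commutation relations hold because $e$ and $\Box$ have weights $2$ and $-2$.

\medskip
\noindent(c) The ring $R$ has no classes of weight $1$, so $\Box p_3(1)=0$. Thus
\[
\Box\big(p_3(1)^2\big)=9\int_C\Big(P_4-\frac1nP_2^2\Big).
\]
Now apply \eqref{radial} and \eqref{values}. \qed

\begin{rmk}
The formulas can be tested on the relation $\Upsilon_{2,5}$ of \cite[\S3.4]{SZ}, which has minimal degree. Applying the rules for $\Box$ to it must give the zero polynomial in $\beta_2,\dots,\beta_5$. At the Chern roots $(1,-1,0,0,0)$, the terms containing a class $\alpha_k$ contribute $-1792/5$, and the terms containing odd classes contribute $1792/5$.
\end{rmk}

\section{Derivations and proof of Theorem \ref{thmD}}\label{sec3}

In this section and the next, we write $R$ for $R\otimes K$. The operator $\Box$ preserves the defect, and the defect of $\{u,v\}$ is the sum of the defects of $u$ and $v$.

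\subsection{Two properties of $\Box$}

\begin{lem}\label{lem:contract}
Let $u_i=p_{a_i}(\gamma_i)$, for $1\leq i\leq k$, be tautological classes of positive defect. Put $a=\sum_ia_i-2(k-1)$. There is a positive integer $c$ such that
\[
\Box^{k-1}(u_1\cdots u_k)\equiv c\,p_a(\gamma_1\cdots\gamma_k)\pmod{\fn\fm}.
\]
\end{lem}

\begin{proof}
By Theorem \ref{thmC}(a), homogeneous classes $v_1,\dots,v_l$ satisfy
\begin{equation}\label{leibniz}
\Box(v_1\cdots v_l)=\sum_iv_1\cdots\Box(v_i)\cdots v_l+\sum_{i<j}\pm\{v_i,v_j\}\prod_{q\neq i,j}v_q,
\end{equation}
with Koszul signs. Hence $\Box(\fm^l)\subset\fm^{l-1}$ for $l\geq2$. We also have $\fn\fm^l=\fm^{l+1}+\alpha_2\fm^l$ and $\Box(\alpha_2v)=\alpha_2\Box v+hv$. It follows that
\begin{equation}\label{filt}
\Box(\fn\fm^l)\subset\fn\fm^{l-1}\qquad(l\geq2).
\end{equation}

The second term in \eqref{bracket} is a sum of products of two tautological classes. For $\{u_i,u_j\}$ it has positive defect, so it lies in $\fn\fm$. Thus, for $k\geq2$,
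\[
\Box(u_1\cdots u_k)\equiv\sum_{i<j}\pm\,a_ia_j\,p_{a_i+a_j-2}(\gamma_i\gamma_j)\prod_{q\neq i,j}u_q\pmod{\fn\fm^{k-1}}.
\]
Apply $\Box^{k-2}$, and use \eqref{filt} and induction on $k$. The classes $u_i$ and $\gamma_i$ have the same parity. So each Koszul sign cancels when the $\gamma_i$ are put back in order, and all the contributions to $c$ are positive.
\end{proof}

\begin{lem}\label{lem:kernel}
Let $v\neq0$ be bihomogeneous.
\begin{enumerate}
\item[(a)] If $v$ has defect $0$ and $\Box^sv=0$, then $\deg v\leq2s-2$.
\item[(b)] If $v$ has defect $1$ and $\Box v=0$, then $\deg v\leq4$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{lem:defect}(a), $v=e^iv_0$ with $v_0$ in $K$, $R^3$ or $K\alpha_3$. For reasons of bidegree $\Box v_0=0$, so $v_0$ is a lowest weight vector of a finite-dimensional $\mathfrak{sl}_2$-module. As $e^iv_0\neq0$, we get $\Box^iv\neq0$. Both statements follow.
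\end{proof}

\subsection{Proof of Theorem \ref{thmD}}

The bihomogeneous components of a derivation are derivations. So suppose that $D\neq0$ is a derivation of degree $-j\leq0$ and weight $m$, with $(j,m)\neq(0,0)$. We derive a contradiction.

\medskip
\noindent\textbf{Step 1. The $\mathfrak{sl}_2$-identity.}
We claim that $D\alpha_2=0$. This is clear from the bidegree unless $j=2$. In that case $D\alpha_2$ is a scalar, and it vanishes because $\alpha_2$ is nilpotent.

Thus $[e,D]=0$ and $[h,D]=mD$. So $D$ is a highest weight vector of the finite-dimensional $\mathfrak{sl}_2$-module $\mathrm{End}_K(R)$. Therefore $m\geq0$ and $\mathrm{ad}(\Box)^{m+1}D=0$, that is,
\begin{equation}\label{serre}
\sum_{i=0}^{m+1}(-1)^i\binom{m+1}{i}\,\Box^{m+1-i}D\,\Box^i=0 .
\end{equation}
Let $k$ be the least defect on which $D$ is nonzero. Since $D$ lowers the defect by $m+j$, we have
\[
k\geq m+j\geq1 .
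\]
By the Leibniz rule, $D$ kills every element of $\fm^2$ of defect $k$.

\medskip
\noindent\textbf{Step 2. If $(j,m,k)=(0,1,2)$, then $D\beta_2=0$.}
In this case $Dp_2(\pt)=b\,p_3(1)$ for some $b\in K$, and $D$ kills $R^3$. Put
\[
y=p_2(\delta_1)\,p_2(\delta_{g+1})\,p_2(\delta_2);
\]
here we use $g\geq2$. By \eqref{bracket} and \eqref{leibniz},
\[
Dy=0,\qquad\Box y=4\,p_2(\pt)\,p_2(\delta_2),\qquad\Box^2y=0 .
\]
Evaluating \eqref{serre} on $y$ gives
\[
0=\Box D\,\Box y=4b\,\Box\big(p_3(1)\,p_2(\delta_2)\big)=24b\,p_3(\delta_2).
\]
Hence $b=0$ by \eqref{low}.

\medskip
\noindent\textbf{Step 3. A vanishing criterion.}
Let $y$ be a product of $k$ tautological classes of defect $1$, and put $z=\Box^{k-1}y$. We claim:
\begin{equation}\label{criterion}
\text{if }D\,\Box^iz=0\text{ for all }i\geq1,\text{ then }Dz=0 .
\end{equation}
For $i\leq k-2$, the class $\Box^iy$ has defect $k$ and lies in $\fm^2$. So the hypothesis gives $D\,\Box^iy=0$ for every $i\neq k-1$. If $k\geq m+2$, we evaluate \eqref{serre} on $\Box^{k-m-2}y$ and find $Dz=0$.

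If $k\leq m+1$, we evaluate \eqref{serre} on $y$ and find
\[
\Box^{m+2-k}Dz=0 .
\]
Suppose that $Dz\neq0$. This class has defect $k-m-j$ and degree $\deg z-j$. Moreover $\deg z\geq\max(3,2k)$ by Lemma \ref{lem:defect}. There are three cases, and we apply Lemma \ref{lem:kernel} to each.
\begin{itemize}
\item If $j=0$ and $k=m$, then $\deg z\leq2$, which is impossible.
\item If $j=1$ and $k=m+1$, then $\deg z\leq1$, which is impossible.
\item If $j=0$ and $k=m+1$, then $\deg z\leq4$. As $m\geq1$, this forces $k=2$, $m=1$ and $z\in K\beta_2$. Then $Dz=0$ by Step 2.
\end{itemize}
This proves \eqref{criterion}.

\medskip
\noindent\textbf{Step 4. Conclusion.}
We apply \eqref{criterion} to the products
\[
y_0=p_3(1)^{k-2}p_2(\delta_1)p_2(\delta_{g+1}),\qquad y_1=p_3(1)^{k-1}p_2(\delta),\qquad y_2=p_3(1)^k,
\]
where $\delta\in H^1(C)$ is arbitrary and $y_0$ is omitted if $k=1$. The class $z_i=\Box^{k-1}y_i$ has defect $k$ and degree $2k+i$. By Lemma \ref{lem:contract}, modulo $\fn\fm=\fm^2+\alpha_2\fm$ the classes $z_0,z_1,z_2$ are nonzero multiples of
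\[
p_k(\pt),\qquad p_{k+1}(\delta),\qquad p_{k+2}(1).
\]

By Lemma \ref{lem:defect}(c), we have $\Box z_0=\Box z_1=0$, and $\alpha_2\fm$ is zero in the bidegrees of $z_0$ and $z_1$. So \eqref{criterion} gives
\[
Dp_k(\pt)=0,\qquad Dp_{k+1}(\delta)=0 .
\]
In particular $D$ kills the space $V$ of classes of defect $k$ and degree $2k$. (This space is zero if $k=1$.)

Now $\Box z_2\in V$ and $\Box^2z_2=0$, so \eqref{criterion} gives $Dz_2=0$. The class $z_2$ is a nonzero multiple of $p_{k+2}(1)$ modulo $\fm^2+\alpha_2V$. Hence $Dp_{k+2}(1)=0$.

By Lemma \ref{lem:defect}(b), $D$ vanishes on all classes of defect $k$. This contradicts the choice of $k$. \qed

\section{Automorphism groups and proof of Theorem \ref{thmA}}\label{sec4}

\subsection{The ring $R$}

We may assume that $K$ is algebraically closed. Indeed, by \eqref{low}, an element of $G$ whose action on $R$ is defined over a subfield is itself defined over that subfield. Let $\varphi\in\Aut(R)$. We compose $\varphi$ with elements of $G(K)$ until it becomes the identity.

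First we arrange that $\varphi(\alpha_2)=\alpha_2$. Write $\varphi=\sum_m\varphi_m$, where $\varphi_m$ raises the weight by $m$. Each $\varphi_m$ commutes with $e$ and satisfies $[h,\varphi_m]=m\varphi_m$. Hence $\varphi_m=0$ for $m<0$. It follows that $\varphi_0$ is an algebra automorphism.

If $\varphi_0^{-1}\varphi$ were not the identity, its first nonzero component of positive weight would be a derivation of degree zero. This is excluded by Theorem \ref{thmD}. So $\varphi$ preserves the weight.

By \eqref{low}, $\varphi$ now scales $\beta_2$ and $\alpha_3$. Composing with an element $(\varrho,t)$ such that $\chi(\varrho)t^2=1$, we arrange that $\varphi$ fixes $\beta_2$ as well as $\alpha_2$. It commutes with $e$ and $h$, and therefore with the third member $-\Box$ of the triple. In particular it preserves the bracket. The identity
\[
\{p_2(\delta),p_2(\delta')\}=4\Big(\int_C\delta\delta'\Big)p_2(\pt)
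\]
shows that $\varphi$ acts symplectically on $R^3\simeq H^1(C)$. Composing with an element of $\Sp_{2g}(K)$, we arrange that it fixes $R^3$ pointwise.

Write $\varphi(\alpha_3)=\mu\alpha_3$. Since $n\geq3$, Theorem \ref{thmC}(c) gives $\mu^2=1$. Composing with $(1,-1)\in G$ if necessary, we arrange that $\mu=1$.

Now $\varphi$ fixes $p_3(1)$ and all the classes $p_2(\gamma)$. By \eqref{bracket},
\[
p_{k+1}(\gamma)=\frac1{3k}\{p_3(1),p_k(\gamma)\}+\frac1n\int_C\gamma\,P_2P_{k-1}\qquad(k\geq2).
\]
Induction on $k$ shows that $\varphi$ fixes every tautological class. Thus $\varphi=\mathrm{id}$, and $\Aut(R)=G(K)$.

\subsection{From $\mathrm{PGL}_n$ to $\GL_n$}

Put $\Lambda=\bigwedge^\bullet H^1(M,K)$, and let $\varphi$ be a graded automorphism of $\Lambda\otimes R$. It acts on $\Lambda^1$ and on the quotient $R$ by the ideal generated by $\Lambda^1$. After composing with an element of $\GL(\Lambda^1)\times G(K)$, both actions are trivial.

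Suppose that $\varphi\neq\mathrm{id}$. Let $j\geq1$ be the largest integer such that $(\varphi-\mathrm{id})(R)\subset\Lambda^{\geq j}\otimes R$. Choose a basis $(\eta_I)$ of $\Lambda^j$, and write
\[
\varphi(u)\equiv u+\sum_I\eta_I\otimes D_I(u)\pmod{\Lambda^{>j}\otimes R},\qquad u\in R .
\]
Since $\varphi$ is multiplicative, each $D_I$ is a derivation of $R$ of degree $-j$. By Theorem \ref{thmD} they all vanish, contrary to the choice of $j$. This completes the proof of Theorem \ref{thmA}. \qed

\begin{proof}[Proof of Corollary \ref{corA}]
By Section \ref{sec1.1}, there is an isomorphism $H^*(M_{n,d})\to H^*(M_{n,d'})$ which matches the tautological classes. Any other isomorphism differs from it by an element of $\GL_{2g}(\BQ)\times G(\BQ)$, and this group preserves the Chern grading. The grading determines the weight, Hodge and perverse filtrations, as recalled in Section \ref{sec0.1}.
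\end{proof}

\section{Integral cohomology and proof of Theorem \ref{thmB}}\label{sec5}

We return to rational coefficients. Let $\lambda=\chi(\varrho)t^2$ be the character by which $G$ acts on $\alpha_2$. The homomorphism
\[
\nu=(t,\lambda):G\longrightarrow\BG_m^2
\]
has kernel $\Sp_{2g}$ and admits a section. Write $\BA_f$ for the finite ad\`eles of $\BQ$, and put $\widehat L_d=L_d\otimes\widehat\BZ$. Let $U\subset G(\BA_f)$ be the stabilizer of $\widehat L_d$; it is an open subgroup.

\subsection{Local isomorphisms}

\begin{lem}\label{lem:local}
\begin{enumerate}
\item[(a)] For every $d'$ prime to $n$, some element of $G(\BA_f)$ carries $\widehat L_d$ to $\widehat L_{d'}$. Any such element satisfies
\[
t,\lambda\in\widehat\BZ^\times,\qquad td\equiv\lambda d'\pmod n .
\]
\item[(b)] We have $\nu(U)=\{(t,\lambda)\in(\widehat\BZ^\times)^2:\ t\equiv\lambda\bmod n\}$.
\end{enumerate}
\end{lem}

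\begin{proof}
(a) Choose $\sigma\in\mathrm{Gal}(\overline\BQ/\BQ)$ with $\sigma(\xi_n^d)=\xi_n^{d'}$, and let $u\in\widehat\BZ^\times$ be its cyclotomic character. It induces an isomorphism between the \'etale cohomology rings of the two character varieties with coefficients in $\widehat\BZ$. By \cite[\S1.3]{SZ}, this isomorphism multiplies classes of weight $w$ in $R\otimes\BA_f$ by $u^{-w}$. So $(1,u^{-1})\in G(\BA_f)$ carries $\widehat L_d$ to $\widehat L_{d'}$.

By \cite[\S\S2.2--2.3]{SZ}, which rests on Markman's integral generators \cite{Ma2}, the image of $L_d^4$ in $R^4/\BQ\alpha_2^2$ is
\[
\BZ\,\beta_2\oplus\BZ\Big(\alpha_3+\frac dn\beta_2\Big).
\]
An element of $G$ scales $\beta_2$ by $t^2$ and $\alpha_3$ by $\lambda t$. If it carries $\widehat L_d$ to $\widehat L_{d'}$, then $t^2$ and $\lambda t$ are units, and $t^2d\equiv\lambda td'$ modulo $n$. This proves (a).

(b) One inclusion is the case $d'=d$ of (a). For the other, the elements constructed above show that $\nu(U)$ contains $(v,v^2)$ for every unit $v\equiv1\bmod n$. It remains to obtain $(v,v)$ for all $v\in\widehat\BZ^\times$.

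The lattice $L_d\subset R$ does not depend on the complex structure of $C$. So we may take $C$ to be defined over $\BQ$, with a rational point. The Higgs moduli space is then defined over $\BQ$, and $\mathrm{Gal}(\overline\BQ/\BQ)$ acts on $\widehat L_d$ by graded ring automorphisms. By Theorem \ref{thmA}, it acts through $U$. The classes $\alpha_2$ and $\alpha_3$ are represented by rational cycles over $\BQ$ of codimensions $1$ and $2$. An element with cyclotomic character $u$ therefore scales them by $u^{-1}$ and $u^{-2}$, so it has $t=\lambda=u^{-1}$. Since the cyclotomic character is surjective, (b) follows.
\end{proof}

\subsection{Proof of Theorem \ref{thmB}}

(a) Let $L$ belong to the genus of $L_d$. Then $L\otimes\BQ$ becomes isomorphic to $R$ over $\overline\BQ$. By Theorem \ref{thmA}, such forms are classified by $H^1(\BQ,G)$. This set is trivial, because $H^1(\BQ,\Sp_{2g})$ and $H^1(\BQ,\BG_m^2)$ are trivial.

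We may therefore regard $L$ as a lattice in $R$. It agrees with $L_d$ at almost all primes. By Theorem \ref{thmA} over the fields $\BQ_p$, it is the image of $L_d$ under an element of $G(\BA_f)$. So the genus is the double coset space
\[
G(\BQ)\backslash G(\BA_f)/U .
\]
Strong approximation \cite[Theorem 7.12]{PR} says that $\Sp_{2g}(\BQ)$ is dense in $\Sp_{2g}(\BA_f)$. Hence $\nu$ identifies the double coset space with
\[
(\BA_f^\times)^2\big/(\BQ^\times)^2\,\nu(U)=(\widehat\BZ^\times)^2\big/\{\pm1\}^2\,\nu(U).
\]
Here the exponents denote Cartesian squares. By Lemma \ref{lem:local}(b), the character $t/\lambda$ identifies this group with $(\BZ/n\BZ)^\times/\{\pm1\}$. By Lemma \ref{lem:local}(a), the class of $L_{d'}$ is $d'/d$. This proves (a).

\medskip
(b) By Theorem \ref{thmA}, $\Aut(L_d)=G(\BQ)\cap U$. Let $(\varrho,t)$ lie in this group. Lemma \ref{lem:local} and $n\geq3$ give $t=\lambda=\pm1$, and hence $t=\chi(\varrho)$.

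The mapping class group of $C$ with a disc removed acts algebraically on $M_{n,d}$. It realizes all the elements $(\varrho,1)$ with $\varrho\in\Sp_{2g}(\BZ)$. So the lattice $L_d^3$ is stable under $\Sp_{2g}(\BZ)$, and is therefore a rational multiple of $p_2(H^1(C,\BZ))$. It follows that
\[
\Aut(L_d)\subset\{(\varrho,\chi(\varrho)):\ \varrho\in\GSp_{2g}(\BZ)\}.
\]
An orientation-reversing mapping class takes $M_{n,d}$ to $M_{n,-d}$, and passing to the dual representation takes $M_{n,-d}$ back to $M_{n,d}$. The composite is an algebraic automorphism sending $\alpha_2$ to $-\alpha_2$. Since $\Sp_{2g}(\BZ)$ has index two in $\GSp_{2g}(\BZ)$, this proves (b). \qed

\begin{proof}[Proof of Corollary \ref{corB}]
An isomorphism of integral cohomology rings preserves the ideal generated by $H^1$ after tensoring with $\BQ$. So it induces an isomorphism $L_d\simeq L_{d'}$, and Theorem \ref{thmB}(a) gives $d'\equiv\pm d\pmod n$. Conversely, $M_{n,d}$ depends only on $d$ modulo $n$, and duality identifies it with $M_{n,-d}$.
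\end{proof}

\end{document}
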